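\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\bH}{\mathbf H}
\newcommand{\HH}{\mathbb H}
\newcommand{\bL}{\mathbf L}
\newcommand{\DD}{\mathbb D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
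\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\sub}[1]{\par\medskip\noindent\textbf{#1}\ }
\newcommand{\claim}[2]{\par\smallskip(#1) {\itshape #2}\par\smallskip\noindent\ignorespaces}
\newenvironment{statement}[1]{\par\medskip\noindent\textbf{#1}\ \itshape}{\par\medskip}

\title{Spirals, Hodge theory and unitary representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Spiral restriction defines a filtration on every simple module with real central character of a geometric graded Hecke algebra. We show that, when the central character is rational, the canonical Hermitian form polarizes this filtration. This is a $p$-adic counterpart of a conjecture of Schmid and Vilonen. For all real central characters we deduce the signatures of the invariant forms and the Hermitian Kazhdan--Lusztig polynomials. In particular we obtain a necessary and sufficient condition for a unipotent representation of a simple adjoint $p$-adic group to be unitary.
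\end{abstract}

\maketitle

\section*{Contents}

Introduction.

1. Recollections on graded Hecke algebras.

2. The spiral filtration.

3. Hodge--Riemann relations at a hyperbolic fixed point.

4. Polarization and unitarity.

5. Jantzen filtrations.

6. Examples.

\section*{Introduction}

\sub{0.1.}
Let $G$ be a connected reductive group over $\CC$, with Lie algebra $\fg$ and nilpotent cone $\cN$. Let $G\times\CC^*$ act on $\fg$ by $(g,z):y\mapsto z^{-2}\Ad(g)y$. We fix a block of the generalized Springer correspondence \cite{L1}. It is given by a Levi subgroup $M$ and an irreducible cuspidal local system $\cL$ on a nilpotent $M$-orbit $C$. Let $\ft$ be the centre of $\Lie M$ and let $W=N_G(M)/M$. Induction of $\cL$ gives a perverse sheaf
\[K=\bigoplus_{\sigma\in\Irr W}\sigma\otimes K_\sigma\]
on $\cN$. The algebra $\bH$ of $(G\times\CC^*)$-equivariant self-extensions of $K$ is a graded Hecke algebra \cite{L3}, \cite{L4}. It is generated by $W$, $\ft^*$ and a central element $r$. We put $\HH=\bH/(r-1/2)$. If $M$ is a maximal torus, $\HH$ is the graded Hecke algebra of $G$ with equal parameters.

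The simple $\HH$-modules are classified by perverse sheaves on graded Lie algebras. The question studied here is how to tell from those sheaves which modules are unitary.

\sub{0.2.}
Let $w_0$ be the longest element of $W$, and write ${}^w\omega$ for the action of $W$ on $\ft^*$. The algebra $\HH$ has an antilinear anti-involution $\bullet$ and a linear involution $\theta$, given for $w\in W$ and real $\omega\in\ft^*$ by
\[w^\bullet=w^{-1},\quad \omega^\bullet=\omega,\qquad \theta(w)=w,\quad\theta(\omega)=-w_0({}^{w_0}\omega)w_0 .\]
Put $h^*=\theta(h^\bullet)$. A module is \emph{Hermitian} if it has a nondegenerate $*$-invariant Hermitian form, and \emph{unitary} if it has a positive definite one.

Consider a simple adjoint group over a $p$-adic field which splits over an unramified extension. Its irreducible unipotent representations correspond to simple modules with real central character of the algebras $\HH$, where $G$ runs through certain fixed point subgroups of the dual group \cite{L5}. By \cite{BM1}, \cite{BM2}, \cite{BC1}, such a representation is unitary if and only if the corresponding module is unitary.

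The unitary modules have been determined for $GL_n$ \cite{Ta}, for groups of small rank (see \cite{Mu}, \cite{C1}), and in the spherical or generic case \cite{Ba}, \cite{BC3}, \cite{C2}. For classical groups, the good parity case is treated in \cite{AM} and corank $4$ in \cite{LLW}. Barbasch and Ciubotaru \cite{BC2} proposed a general approach modelled on the algorithm of \cite{ALTV} for real groups. They showed that a simple module with real central character has a nondegenerate $\bullet$-invariant form, and they made a conjecture about the way its signature changes at reducibility points.

\sub{0.3.}
Let $s\in\fg$ be a real semisimple element (see 0.11). For $k\in\RR$ let $\fg_k$ be the $k$-eigenspace of $\ad(s)$. Put
\[G_0=Z_G(s),\qquad \fp_1=\bigoplus_{k\ge1}\fg_k,\qquad\fu_1=\bigoplus_{k>1}\fg_k .\]
For a complex $B$ on $\cN$, let $\Res(B)$ be the direct image with compact support of $B|_{\fp_1}$ under the projection $\fp_1\to\fg_1$. For rational $s$ this is the \emph{spiral restriction} of Lusztig and Yun \cite[6.1]{LY1}, in the case $m=\epsilon=\eta=1$. The complex $\Res(K)$ is semisimple:
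\[\Res(K)\cong\bigoplus_{Q,\,k}Q[-k]\otimes V_Q^k .\tag{a}\]
Here $Q$ runs through the simple $G_0$-equivariant perverse sheaves on $\fg_1$, and $V_Q=\bigoplus_kV_Q^k$ is a graded representation of $W$.

The $Q$ with $V_Q\ne0$ index the simple $\HH$-modules $L_Q$ whose central character is given by $s$. Let $k(Q)$ be the lowest degree occurring in $V_Q$. In Section 2 we define a $W$-stable filtration
\[0=F_{-1}\subset F_0\subset F_1\subset\dots\]
of $L_Q$, with $\ft^*F_p\subset F_{p+1}$ and $\gr_pL_Q=V_Q^{k(Q)+2p}$. We call it the \emph{spiral filtration}. Our main result is proved in 4.1.

\begin{statement}{Theorem 0.4.}
Assume that $s$ is rational. The $\bullet$-invariant Hermitian form on $L_Q$ is nondegenerate on every $F_p$. After multiplication by $\pm1$, it is $(-1)^p$-definite on $F_p\cap F_{p-1}^\perp$ for every $p$.
\end{statement}

\sub{0.5.}
We introduce the polynomials
\[\Pi_{\sigma,Q}(q)=\sum_p\dim\Hom_W\bigl(\sigma,V_Q^{k(Q)+2p}\bigr)\,q^p .\]
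They are the graded multiplicities of $Q$ in $\Res(K_\sigma)$, and $\Pi_{\sigma,Q}(1)$ is the multiplicity of $\sigma$ in $L_Q$. If $L=L_Q$ is Hermitian, there is an involution $\theta_L$ of $L$, unique up to sign, such that $\theta_Lh=\theta(h)\theta_L$ for $h\in\HH$. The next result, proved in 4.2 and 4.3, holds for every real $s$.

\begin{statement}{Theorem 0.6.}
Let $L=L_Q$. In what follows the signs $\pm$ do not depend on $\sigma$ or $p$.

{\rm(a)} The $\bullet$-invariant form on $\Hom_W(\sigma,L)$ has signature $\pm\Pi_{\sigma,Q}(-1)$.

{\rm(b)} Assume that $L$ is Hermitian. Then $\theta_L$ preserves the spiral filtration, and the $*$-invariant form on $\Hom_W(\sigma,L)$ has signature
\[\pm\sum_p(-1)^p\tr\bigl(\theta_L,\Hom_W(\sigma,\gr_pL)\bigr).\]
The module $L$ is unitary if and only if $\theta_L$ acts on every $\gr_pL$ as $\pm(-1)^p$.

{\rm(c)} Assume that $w_0=-1$ on $\ft$, and let $\sigma(w_0)$ be the scalar by which $w_0$ acts on $\sigma$. Then $L$ is unitary if and only if
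\[\Pi_{\sigma,Q}(-q)=\pm\,\sigma(w_0)\,\Pi_{\sigma,Q}(q)\quad\text{for all }\sigma\in\Irr W.\]
\end{statement}

By 0.2, this decides the unitarity of every irreducible unipotent representation of the $p$-adic groups considered there. Part (c) applies when $W$ is of type $B_n$, $D_{2n}$, $E_7$, $E_8$, $F_4$ or $G_2$. It involves only multiplicities of perverse sheaves. For equal parameters these can be computed from the root system (see 6.1).

\sub{0.7.}
Let $Q=\IC(\cO,\cE)$ and $Q'=\IC(\cO',\cE')$ be two sheaves occurring in 0.3(a). Let $P_{Q,Q'}(q)$ be the polynomial in which the coefficient of $q^i$ is the multiplicity of $\cE$ in $\mathcal H^{2i-\dim\cO'}(Q')|_\cO$. The standard module $\Delta_Q$ has a Jantzen filtration, obtained by dilating its continuous parameter (see 5.1). Each layer $J_n(\Delta_Q)$ has a nondegenerate $\bullet$-invariant form, and $J_0(\Delta_Q)=L_Q$. We fix a nondegenerate $\bullet$-invariant form on each $L_Q$, and we normalize the form on $\Delta_Q$ so that it induces this one.

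\begin{statement}{Theorem 0.8.}
There are signs $\varepsilon(Q)$ with the following property. For all $Q,Q',n$, put $i=(\dim\cO'-\dim\cO-n)/2$. The module $J_n(\Delta_Q)$ is semisimple, and the multiplicity of $L_{Q'}$ in it is the coefficient of $q^i$ in $P_{Q,Q'}$. The form on the multiplicity space is definite, of sign $(-1)^i\varepsilon(Q)\varepsilon(Q')$.
\end{statement}

Thus the Hermitian Kazhdan--Lusztig polynomial is $\varepsilon(Q)\varepsilon(Q')P_{Q,Q'}(-q)$. This is the relation conjectured in \cite{BC2}, where it was checked for regular central characters and in examples of types $B_2$ and $G_2$. The new part of Theorem 0.8 is the assertion about signs. Multiplicity statements of this kind were known; see \cite{Su} for type $A$, and \cite{Gr}, \cite{FH} for their derivation from the hard Lefschetz theorem.

\sub{0.9.}
The shape of Theorem 0.4 is taken from the conjecture of Schmid and Vilonen \cite{SV} on the Hodge filtration of a Harish-Chandra module. Davis and Vilonen \cite{DV} proved the analogue of Theorem 0.6 for real groups, and the analogue of Theorem 0.8 is in \cite{ALTV}. For real groups the filtration comes from Beilinson--Bernstein localization. Here it comes instead from the geometry of the dual group.

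The main new ingredient is Proposition 3.3, a form of the Hodge--Riemann relations at a fixed point of a $\CC^*$-action which may have weights of both signs. When all weights have the same sign, it reduces to the local hard Lefschetz theorem of Bernstein and Lunts \cite[\S14]{BL} and its Hodge--Riemann companion (compare \cite{Wi}). The proof combines Saito's theory with a geometric invariant theory quotient and a residue formula of the type found in \cite{Ka}.

The results have three limitations. We prove the definiteness in Theorem 0.4 only for rational $s$, although its consequences 0.6 and 0.8 hold for all real $s$. Theorem 0.6 is a criterion, and we do not turn it into a list. Finally, we do not treat the double affine Hecke algebras attached to $\ZZ/m$-gradings.

\sub{0.10.}
Section 1 realizes $\bullet$ and $\theta$ geometrically. Section 2 constructs the spiral filtration and describes it, together with the form, on a transversal slice. Section 3 is independent of the first two and contains the Hodge theory. Theorems 0.4 and 0.6 are deduced in Section 4, and Theorem 0.8 in Section 5. Section 6 explains how to compute $\Pi_{\sigma,Q}$ and works out some cases.

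\sub{0.11. Notation.}
Varieties are complex and sheaves have complex coefficients. Equivariant derived categories are those of \cite{BL}. We write $\DD_X$ for the dualizing complex, $\bar B$ for the complex conjugate of a complex $B$, and $i_x$ for the inclusion of a point $x$.

A semisimple element of $\fg$ is \emph{real} (resp.\ \emph{rational}) if its eigenvalues in all algebraic representations of $G$ are real (resp.\ rational). For a torus $T$ we identify $S_T=H_T^*(\mathrm{point})$ with the algebra of polynomial functions on $\Lie T$. We write $H_{T,Y}(X,B)$ for equivariant cohomology with supports in $Y$.

A \emph{Hodge module} means a direct summand of the complexification of a polarizable real Hodge module \cite{S1}, \cite{S2}. A polarization of $\cF$ is regarded as a pairing $\cF\otimes\bar\cF\to\DD_X$. The Hodge modules that we use as coefficients are sums of Tate twists of intersection complexes of local systems with finite monodromy.

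The \emph{signature} of a Hermitian form is the number of its positive squares minus the number of its negative squares.

\section*{1. Recollections on graded Hecke algebras}

We collect the facts about $K$ that will be needed, and we give geometric descriptions of $\bullet$ and $\theta$.

\sub{1.1.}
Let $P$ be a parabolic subgroup with Levi subgroup $M$, and let $\fn$ be the nilradical of $\Lie P$. The smooth variety $\dot\cN=G\times^P(C+\fn)$ has even dimension $d$. It is open in $G\times^P(\bar C+\fn)$, which has a projective map $\pi$ to $\cN$. From $\cL$ we obtain an equivariant local system $\dot\cL$ on $\dot\cN$ with finite monodromy. Since $\cL$ is clean \cite{L2}, the extension by zero $\dot\cL^\sharp$ of $\dot\cL$ is an intersection complex. By definition $K=\pi_*\dot\cL^\sharp[d]$. We use the following results of Lusztig.
\claim{a}{$K$ is perverse. The fibre of $\dot\cN$ over a point of an orbit $\cO$ has dimension at most $(d-\dim\cO)/2$.}
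(See \cite{L1}.)
\claim{b}{The stalks and costalks of $K$ vanish in odd degrees.}
(See \cite[24.8]{L2}.)
\claim{c}{As a graded vector space, $\bH=\CC[W]\otimes S(\ft^*)\otimes\CC[r]$, with $\ft^*$ and $r$ in degree $2$. For each simple reflection $s_\alpha$ and each $\omega\in\ft^*$ we have
\[\omega s_\alpha-s_\alpha({}^{s_\alpha}\omega)=c_\alpha r\la\omega,\alpha^\vee\ra ,\]
where $c_\alpha$ is a nonzero real number depending only on the $W$-orbit of $\alpha$.}
(See \cite{L3}, \cite{L4} and \cite[\S1]{So}.) A character of $M$, viewed in $\ft^*$, acts as the equivariant Chern class of the corresponding line bundle on $G/P$. The element $r$ is the equivariant parameter of $\CC^*$.

\sub{1.2.}
The relation in 1.1(c) characterizes $s_\alpha$:
\claim{a}{If $a\in\CC[W]$ satisfies $\omega a-a({}^{s_\alpha}\omega)=c_\alpha r\la\omega,\alpha^\vee\ra$ for all $\omega\in\ft^*$, then $a=s_\alpha$.}
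Indeed, $a'=a-s_\alpha$ satisfies $\omega a'=a'({}^{s_\alpha}\omega)$. Reducing modulo $r$, and using that $W$ acts faithfully on $\ft$, we find that $a'$ is a multiple of $s_\alpha$. This multiple is zero because $c_\alpha\ne0$.

\sub{1.3. The polarization of $K$.}
Give $\dot\cL$ the Hodge type $(0,0)$ and an invariant positive definite form. Poincar\'e duality then yields an equivariant perfect Hermitian pairing $K\otimes\bar K\to\DD_\cN$. We show:
\claim{a}{$K$ is a pure Hodge module, polarized by this pairing up to a constant factor. The group $W$ acts by automorphisms of this Hodge module.}
Since $K$ is perverse, it is its own primitive part for the relative Lefschetz operator of $\pi$. The first assertion is therefore a case of \cite[5.3.1]{S1}. The summand of $K$ with strict support $\bar\cO$ comes from a local system on $\cO$. Its stalk is $H_c^{d-\dim\cO}$ of a fibre of $\dot\cN$, with coefficients in $\dot\cL$. By 1.1(a), this stalk is zero or a summand of the top cohomology with compact support of a finite cover of the fibre. So it has a single Hodge type $(a,a)$. Hence every endomorphism of the perverse sheaf $K$ respects the Hodge structure. This proves (a).
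\claim{b}{The adjoint of $h\in\bH$ for this pairing is $h^\bullet$, where $r^\bullet=r$.}
Taking adjoints is an antilinear anti-automorphism $\dagger$ of the graded algebra $\bH$. It fixes $r$ and the real elements of $\ft^*$, since these act by cup product with real classes. Apply $\dagger$ to the relation in 1.1(c), and replace $\omega$ by ${}^{s_\alpha}\omega$. We see that $s_\alpha^\dagger$ satisfies the hypothesis of 1.2(a). Hence $s_\alpha^\dagger=s_\alpha$, and (b) follows.

\sub{1.4. Compact conjugation.}
Let $j$ be an antiholomorphic involution of $G$ which preserves $M$ and has compact fixed point group. Extend it to $G\times\CC^*$ by $z\mapsto\bar z$. The parabolic subgroup $j(P)$ is opposite to $P$. So it equals $nPn^{-1}$, where $n\in N_G(M)$ represents $w_0$ \cite[9.2]{L1}.

The automorphism $\Ad(n^{-1})j$ of $M$ takes cuspidal pairs to cuspidal pairs. It acts trivially on the component group of the centre of $M$, since this group is a quotient of the maximal compact subgroup of the centre of $G$. A cuspidal pair is determined by its central character \cite{L1}. Hence $(C,\cL)$ is preserved. The homeomorphism
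\[(g,y)\mapsto\bigl(j(g)n,\ \Ad(n^{-1})j(y)\bigr)\]
of $\dot\cN$ therefore gives an isomorphism $j^*K\cong K$. By transport of structure we obtain a $\CC$-linear automorphism $\phi$ of the graded algebra $\bH$. We have
\claim{a}{$\phi(r)=-r$, $\phi(\omega)={}^{w_0}\omega$ and $\phi(w)=w_0ww_0$.}
The first two formulas express the action of $\Ad(n^{-1})j$ on the characters of a maximal compact subgroup of $M\times\CC^*$. Now apply $\phi$ to the relation in 1.1(c). We see that $\phi(s_\alpha)$ satisfies the hypothesis of 1.2(a) for the simple root $-{}^{w_0}\alpha$. This gives the third formula.

Consequently $\theta$ is induced by the automorphism of $\bH$ which is $h\mapsto(-1)^pw_0\phi(h)w_0$ in degree $2p$.

\section*{2. The spiral filtration}

We define the filtration and then express it, along with the invariant form, through local cohomology on a Slodowy slice.

\sub{2.1.}
Let $s$ be real and put $\xi=(s,1/2)\in\Lie(G\times\CC^*)$. Let $T$ be the smallest algebraic subtorus of $G\times\CC^*$ whose Lie algebra contains $\xi$. It is central in $G_0\times\CC^*$, and it has dimension $1$ if $s$ is rational. The element $\xi$ acts on $\fg_k$ by $k-1$. Thus $\fg^T=\fg_1$, and $\Res$ is the hyperbolic restriction for any cocharacter of $T$ whose direction is close to that of $\xi$.

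By Braden's theorem \cite{Br}, $\Res(K)$ is pure. Hence a decomposition 0.3(a) exists in the $(G_0\times\CC^*)$-equivariant derived category; compare \cite[6.1(a)]{LY1}. We fix one. Since $T$ acts trivially on $\fg_1$, the $T$-equivariant self-extension algebra of $\Res(K)$ is
\[\bigoplus_{Q,Q'}\Hom^*(Q,Q')\otimes\Hom(V_Q,V_{Q'})\otimes S_T ,\tag{a}\]
where $\Hom^*(Q,Q')$ is nonequivariant. The terms involving $\Hom^{>0}(Q,Q')$ form an ideal, and the quotient is $\bigoplus_Q\End(V_Q)\otimes S_T$. By functoriality $\bH$ maps to the algebra (a). Therefore
\[\bL_Q=V_Q\otimes S_T\]
is a graded $\bH$-module. Up to isomorphism it is independent of the chosen decomposition.

Let $L_Q$ be the fibre of $\bL_Q$ at $\xi$. It is an $\HH$-module. We define $F_pL_Q$ to be the image of the part of $\bL_Q$ of degree $k(Q)+2p$. We shall see in 2.4(c) that all degrees occurring in $V_Q$ have the same parity. So $F_pL_Q$ is the sum of the $V_Q^k$ with $k\le k(Q)+2p$, and the properties stated in 0.3 hold.

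\sub{2.2.}
The classification theorem of \cite[\S8]{L4} (see also \cite[8.6]{CG} and \cite[\S2]{So}) can be stated as follows.
\claim{a}{The modules $L_Q$ with $V_Q\ne0$ are simple. This gives a bijection between the $G$-conjugacy classes of such pairs $(s,Q)$ and the simple $\HH$-modules with real central character.}
In these references $\Res(K)$ is replaced by $K^s$, the direct image with compact support of $\dot\cL[d]$ from $\dot\cN^T$ to $\fg_1$. There are restriction maps $\Res(K)\to K|_{\fg_1}\to K^s$. The stalks of their cones are cohomology groups with compact support of varieties without $T$-fixed points. Both maps therefore become isomorphisms when $S_T$ is localized at $\xi$, and the two constructions give the same modules.

\sub{2.3. Passage to a slice.}
Let $\cO$ be a $G_0$-orbit in $\fg_1$ and let $x\in\cO$. Choose an $\mathfrak{sl}_2$-triple $(x,h,f)$ with $h\in\fg_0$ and $f\in\fg_{-1}$. Let $\fz$ be the centralizer of $f$ in $\fg$, and put
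\[X=(x+\fz)\cap\cN,\qquad K_X=K|_X[-\dim Gx].\]
By transversality, $K_X$ is a polarized Hodge module.

Let $\Gamma$ be the group of all $(g,z)\in G_0\times\CC^*$ which fix $x$ and satisfy $\Ad(g)h=h$. It acts on $X$ and contains $T$. Its component group is $A=\pi_0(Z_{G_0}(x))$. It also contains the one-dimensional torus $T_h$ whose Lie algebra is spanned by $\kappa=(h,1)$. All weights of $\kappa$ on $\fz$ are negative, so $T_h$ contracts $X$ to $x$.

Let $X^+$, $X^0$, $X^-$ and $Y$ be the sets of those $x+y\in X$ for which $y$ lies in the sum of the $\fg_k$ with $k\ge1$, $k=1$, $k\le1$ and $k<1$, respectively. Thus $X^0=X^T$, and this is a transversal slice to $\cO$ in $\fg_1$. Let $i^\pm:X^\pm\to X$ be the inclusions and $p^\pm:X^\pm\to X^0$ the projections. By \cite{Br} we have, functorially,
\[R:=p^+_!(i^+)^*K_X\cong p^-_*(i^-)^!K_X .\]
We show:
\claim{a}{Up to an even shift, $R$ is isomorphic to $\Res(K)|_{X^0}$, compatibly with the actions of $\Gamma$ and $\bH$.}
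Let $\fv=[f,\fg]\cap\bigoplus_{k>0}\fg_k$. Consider the $\Gamma$-equivariant map of affine spaces
\[\fv\times X^+\to X^0+\fu_1,\qquad(v,y)\mapsto\Ad(\exp v)y .\]
Its differential at $(0,x)$ is bijective, by the representation theory of $\mathfrak{sl}_2$. For $c\gg0$ the element $c\xi-\kappa$ has only positive weights on the target. Hence the map is an isomorphism. It commutes with the projections to $X^0$. By equivariance, the inverse image of $K$ is canonically pulled back from $X^+$. Now (a) follows by taking direct images with compact support to $X^0$.

For a simple $G_0$-equivariant perverse sheaf $Q'=\IC(\cO',\cE')$ on $\fg_1$, we put $Q'_X=Q'|_{X^0}[-\dim\cO]$. If $\cO'=\cO$, this is the skyscraper sheaf at $x$ with stalk $\cE'_x$. Otherwise its costalk at $x$ lies in positive degrees and its stalk at $x$ in negative degrees.

\sub{2.4. The invariant form.}
Put $\Lambda=H_{T,Y}(X,K_X)$. Consider the maps of $\bH$-modules
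\[H_{T,\{x\}}(X,K_X)\to\Lambda\to H_{T,X^-}(X,K_X)\to H_T(X,K_X).\tag{a}\]
The torus $T$ has no fixed points on $Y-\{x\}$ or on $X-X^-$. So the first and third maps become isomorphisms after localization at $\xi$. By base change and contraction, the middle map is
\[H_T(i_x^!R)\to H_T(i_x^*R).\tag{b}\]
In particular $\Lambda$ is free over $S_T$. By 1.1(b) and contraction, the two outer terms of (a) are free and lie in even degrees. The polarization makes each of them the Hermitian dual of the other. It follows that $\Lambda$ also lies in even degrees. With 2.3(a), this gives:
\claim{c}{If $Q$ has support $\bar\cO$ and $V_Q^k\ne0$, then $k\equiv\dim\cO\pmod2$.}

Let $\Delta$ be the fibre at $\xi$ of $\Lambda$, or equivalently of $H_{T,\{x\}}(X,K_X)$. Cup product followed by integration defines a Hermitian form $\la\,,\ra$ on $\Delta$. This form is $A$-invariant, and it is $\bullet$-invariant by 1.3(b). Its radical is the kernel of the map induced by (b) on the fibres at $\xi$. Let $\bar\Delta$ be the quotient of $\Delta$ by the radical.

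By 2.3(a) and the last paragraph of 2.3, the image of (b) is, up to a shift, the sum of the $\cE_x\otimes\bL_Q$ over all $Q=\IC(\cO,\cE)$. We conclude:
\claim{d}{As a module over $A$ and $\HH$, we have $\bar\Delta=\bigoplus_{Q=\IC(\cO,\cE)}\cE_x\otimes L_Q$. The images of the spaces $\Lambda^{2p}$ in $\bar\Delta$ form a filtration. It is the direct sum of the spiral filtrations, each shifted by an integer.}
The summands in (d) are orthogonal. Choosing an $A$-invariant positive definite form on $\cE_x$, we obtain a nondegenerate $\bullet$-invariant form on $L_Q$. By Schur's lemma such a form is unique up to a real factor.

\sub{2.5. The involution $\theta_L$.}
Let $L=L_Q$. Since $L$ has a nondegenerate $\bullet$-invariant form, it is Hermitian if and only if it is isomorphic to its twist by $\theta$. We show:
\claim{a}{If $L$ is Hermitian, then $\theta_L$ is the fibre at $\xi$ of an $S_T$-linear involution $\Theta$ of $\bL_Q$ of degree $0$, which intertwines the action of $\bH$ with its twist by $\theta$. In particular $\theta_L$ preserves the spiral filtration.}
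The conjugation $j$ of 1.4 takes the spaces $\fg_k$ for $s$ to the spaces $\fg_k$ for $j(s)$. So it induces a degree preserving bijection $\bL_Q\to\bL_{j_*Q}$, which intertwines $h\in\bH$ with $\phi(h)$. Since $j$ is antiholomorphic, it takes an element of $S_T$ of degree $2$ with value $c$ at $\xi$ to an element with value $-c$ at $j(\xi)$.

Multiply this bijection by $(-1)^p$ in degree $k(Q)+2p$, and compose it with $w_0$. The resulting map is compatible with evaluation at $\xi$ and $j(\xi)$. By 1.4 it intertwines $h$ with $\theta(h)$.

If $L$ is Hermitian, 2.2(a) shows that some $g\in G$ carries $(j(s),j_*Q)$ to $(s,Q)$. Composing with $g$ we obtain a map $\Theta:\bL_Q\to\bL_Q$. The automorphism $\Ad(g)j$ acts on the cocharacter lattice of $T$ and fixes $\xi$. By the minimality of $T$ it acts trivially on this lattice, so $\Theta$ is $S_T$-linear.

Now let $\xi'=(s',1/2)$ be a real point of $\Lie T$ near $\xi$. Then $s'$ and $s$ have the same $G_0$, $\fg_1$ and $\fp_1$. Hence the fibre of $\bL_Q$ at $\xi'$ is the simple module attached to $(s',Q)$. Thus $\Theta^2$ is a scalar on all these fibres. Having degree $0$, it is a constant, and we can normalize it to be $1$. This proves (a).

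\section*{3. Hodge--Riemann relations at a hyperbolic fixed point}

This section makes no use of Lie theory. The notation is chosen to agree with that of Section 2 in the application.

\sub{3.1.}
We recall the relative hard Lefschetz theorem and the relative Hodge--Riemann relations \cite[5.3.1]{S1}; see also \cite{dCM}. We need them only for the summands supported at one point.

Let $Z\to B$ be a projective morphism, $\eta$ the Chern class of a relatively ample line bundle, and $\cF_Z$ a polarized pure Hodge module on $Z$. Let $Z_b$ be the fibre over a point $b\in B$, and put
\[E^k=\text{image of }\ H^k_{Z_b}(Z,\cF_Z)\to H^k(Z_b,\cF_Z).\]
By the decomposition theorem, $E^k$ is the summand supported at $b$ of the $k$-th perverse direct image of $\cF_Z$. It is a pure Hodge structure. By Verdier duality, $E^0$ is the quotient of $H^0_{Z_b}(Z,\cF_Z)$ by the radical of the intersection form. For $k\ge0$ the map $\eta^k:E^{-k}\to E^k$ is bijective. Let $E^{-k}_{pr}$ be the kernel of $\eta^{k+1}$ on $E^{-k}$. Then:
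\claim{a}{The decomposition $E^0=\bigoplus_{l\ge0}\eta^lE^{-2l}_{pr}$ and the Hodge decomposition are orthogonal. After multiplication by one nonzero constant, the intersection form is $(-1)^{a+l}$-definite on the part of $\eta^lE^{-2l}_{pr}$ of Hodge type $(a,a')$, for all $a,a',l$.}

\sub{3.2.}
Let $T=\CC^*$ and write $S_T=\CC[u]$. Let $X$ be an affine $T$-variety and $x\in X$ a fixed point. Let $\cF$ be a $T$-equivariant polarized pure Hodge module on $X$. Put
\[Y=\{y\in X;\ \lim_{z\to\infty}z\cdot y=x\},\qquad\Lambda=H_{T,Y}(X,\cF).\]
Each $\Lambda^i$ is a mixed Hodge structure. We have $Y^T=\{x\}$, so the localization theorem gives an integration map
\[\textstyle\int_Y:H_{T,Y}(X,\DD_X)=H^{BM,T}_*(Y)\to\CC[u,u^{-1}].\]
Let $\Delta$ be the quotient of the even part of $\Lambda$ by $u-1$. It carries the form $\la\alpha,\beta\ra=(\int_Y\alpha\cup\bar\beta)|_{u=1}$. Let $\bar\Delta$ be the quotient of $\Delta$ by the radical. Let $F_p$ be the image of $\Lambda^{2p}$ in $\bar\Delta$.

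\begin{statement}{Proposition 3.3.}
There is a pure Hodge structure on $\bar\Delta$ for which all the maps $\Lambda^{2p}(p)\to\bar\Delta$ are morphisms. The form is nondegenerate on each $F_p$, and the Hodge decomposition is orthogonal. After multiplication by one nonzero constant, the form is $(-1)^{a+p}$-definite on the part of $F_p\cap F_{p-1}^\perp$ of Hodge type $(a,a')$, for all $a,a',p$.
\end{statement}

The proof occupies 3.4--3.7. We shall identify $\bar\Delta$ with a space $E^0$ as in 3.1, in such a way that the $F_p$ become the images of the powers of $\eta$.

\sub{3.4.}
Embed $X$ equivariantly as a closed subvariety of a representation of $T$, with $x=0$. Choose coordinates $y_i$ of weights $w_i$. We first reduce to the case where every $w_i$ is $0$ or $\pm1$.

Consider the finite map between affine spaces given by $y_i=\tilde y_i^{\,|w_i|}$ if $w_i\neq0$, and by $y_i=\tilde y_i$ otherwise. It is equivariant if $\tilde y_i$ is given the weight $\operatorname{sign}(w_i)$. Let $\tilde X$ be the reduced inverse image of $X$, and $\varphi:\tilde X\to X$ the induced map. Then $\varphi^{-1}(0)=\{0\}$, and $\varphi^{-1}(Y)$ is the analogue of $Y$ for $\tilde X$.

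Take a summand of $\cF$ with irreducible strict support $X_1$. Pull it back to a dense open subset of $\varphi^{-1}(X_1)$ which is \'etale over $X_1$, and form the intermediate extension. Let $\tilde\cF$ be the sum of these extensions. It is equivariant, and it can be polarized so that $\cF$ is an orthogonal direct summand of $\varphi_*\tilde\cF$. All the constructions of 3.2 commute with $\varphi_*$ and with orthogonal sums. So the proposition for $\tilde\cF$ implies the proposition for $\cF$. From now on we assume that all weights are $0$ or $\pm1$.

\sub{3.5.}
The $\CC[u]$-module $\Lambda$ is finitely generated. Choose an odd integer $N>0$ so large that $\Lambda^{N-1}\to\Delta$ is surjective. Let $T$ act on $\CC^N$ with weight $-1$, and put
\[X'=X\times\CC^N,\qquad Y'=Y\times\CC^N,\qquad\cF'=\cF\boxtimes\CC[N].\]
Then $H^i_{T,Y'}(X',\cF')=\Lambda^{i+N}$.

Let $U\subset X'$ be the set of points having a nonzero coordinate of weight $-1$. The action of $T$ on $U$ is free. The quotient $Z=U/T$ is the geometric invariant theory quotient of $X'$ for a nontrivial character of $T$. It is projective over the affine quotient $B=X'/\!/T$, and one of the classes $\pm u$ descends to a relatively ample class $\eta$.

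Let $b\in B$ be the image of $0$. A point of $X'$ lies over $b$ if and only if it tends to $0$ as $z\to0$ or as $z\to\infty$. No point of $U$ does the former. Hence
\[Z_b=(Y'-\{0\})/T .\]
The restriction $\cF'|_U$ is the inverse image of $\cF_Z[1]$ for a polarized pure Hodge module $\cF_Z$ on $Z$. We show:
\claim{a}{For $k\le0$, restriction to $U$ gives an isomorphism $\Lambda^{N-1+k}\to H^k_{Z_b}(Z,\cF_Z)$.}
This map occurs in the exact sequence
\[H^{k-1}_{T,\{0\}}(X',\cF')\to H^{k-1}_{T,Y'}(X',\cF')\to H^{k-1}_{T,Y'-\{0\}}(U,\cF')\to H^k_{T,\{0\}}(X',\cF').\]
Since $\cF$ is perverse, the costalk of $\cF'$ at $0$ lies in degrees $\ge N$. So the two outer terms vanish, and (a) is proved.

\sub{3.6.}
We show:
\claim{a}{Under the isomorphism 3.5(a) for $k=0$, the form $\la\,,\ra$ on $\Lambda^{N-1}$ is the intersection form on $H^0_{Z_b}(Z,\cF_Z)$, up to a constant sign.}
Let $\alpha,\beta\in\Lambda^{N-1}$. Regarded as classes on $X'$ they have degree $-1$, so their product is an element $\gamma\in H_2^{BM,T}(Y')$. The integral over $\CC^N$ of its fundamental class is $(-u)^{-N}$. Hence, with a sign independent of $\alpha$ and $\beta$,
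\[\textstyle\int_{Y'}\gamma=\pm u^{-N}\int_Y\alpha\cup\bar\beta=\pm\la\alpha,\beta\ra\,u^{-1}.\]
On the other hand, the intersection number on $Z$ is, up to a fixed sign, the degree of the image of $\gamma$ under
\[H_2^{BM,T}(Y')\to H_2^{BM,T}(Y'-\{0\})=H_0(Z_b).\]
This map is bijective, because the equivariant homology of a point vanishes in positive degrees. So $H_2^{BM,T}(Y')$ is spanned by the classes of closures of one-dimensional orbits. Such a closure is a line of weight $-1$. Its integral is $-u^{-1}$, and its image in $H_0(Z_b)$ has degree $1$. This proves (a).

\sub{3.7. End of the proof of Proposition 3.3.}
By 3.6(a) and the choice of $N$, the spaces $E^0$ and $\bar\Delta$ are both the quotient of $\Lambda^{N-1}$ by the radical of the same form. Thus $E^0=\bar\Delta$. We give $\bar\Delta$ the Hodge structure of $E^0$, with the Tate twist that makes it a quotient of $\Lambda^{N-1}((N-1)/2)$. Multiplication by $u$ is a morphism $\Lambda^{2p}(p)\to\Lambda^{2p+2}(p+1)$, and it induces the identity on $\bar\Delta$. So this Hodge structure is independent of $N$, and the first assertion of 3.3 holds.

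Let $2p=N-1-2l$ with $l\ge0$. By 3.5(a) with $k=-2l$, the image of $u^l\Lambda^{2p}$ in $E^0$ is $\eta^lE^{-2l}$. Therefore
\[F_p=\eta^lE^{-2l}=\bigoplus_{l'\ge l}\eta^{l'}E^{-2l'}_{pr}.\]
By 3.1(a), the form is nondegenerate on $F_p$, and $F_p\cap F_{p-1}^\perp=\eta^lE^{-2l}_{pr}$. Since $p+l$ is constant, the signs in 3.1(a) are those asserted in 3.3. For $2p>N-1$ we have $F_p=F_{p-1}=\bar\Delta$. The proposition is proved.

\section*{4. Polarization and unitarity}

In this section we apply Proposition 3.3 to the slice of 2.3.

\sub{4.1. Proof of Theorem 0.4.}
Let $s$ be rational and let $Q=\IC(\cO,\cE)$. Identify $T$ with $\CC^*$ so that $\xi$ is a positive multiple of the standard generator of $\Lie T$. Apply Section 3 to the variety $X$ and the point $x$ of 2.3, with $\cF=K_X$. Then $Y$ and $\Lambda$ have the same meaning in 3.2 as in Section 2. The same is true of $\bar\Delta$, with its form and filtration, after $u$ is rescaled by a positive number.

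We claim that the Hodge decomposition of $\bar\Delta$ is stable under $A$ and $\HH$. For $A$ this holds because $K_X$ is $\Gamma$-equivariant as a Hodge module. For $W$ it follows from 1.3(a). A character of $M$ acts on $\Lambda$ by cup product with the Chern class of an algebraic line bundle, which is a morphism $\Lambda^{2p}(p)\to\Lambda^{2p+2}(p+1)$. These characters span $\ft^*$, so the claim follows.

By 2.2(a) and 2.4(d), the space $\bar\Delta$ is a sum of pairwise nonisomorphic simple modules over $\CC[A]\otimes\HH$. Hence the summand $\cE_x\otimes L_Q$ has a single Hodge type $(a,a')$. On this summand the factor $(-1)^a$ in Proposition 3.3 is constant. The theorem now follows from 3.3 and 2.4(d).

\sub{4.2. Proof of Theorem 0.6 for rational $s$.}
Put $L^p=F_p\cap F_{p-1}^\perp$, and normalize the form as in Theorem 0.4. Then $L=\bigoplus_pL^p$ is a $W$-stable orthogonal decomposition. We have $L^p\cong\gr_pL$, and the form is $(-1)^p$-definite on $L^p$. This proves (a).

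Assume that $L$ is Hermitian. By 2.5(a), $\theta_L$ preserves each $F_p$. The form $\la\theta_L\alpha,\theta_L\beta\ra$ is $\bullet$-invariant, so it equals $\pm\la\alpha,\beta\ra$. The sign is $+$, because both forms are positive definite on $F_0\ne0$. Hence $\theta_L$ is a self-adjoint involution which preserves each $L^p$. It follows that
\[(\alpha,\beta)=\la\alpha,\theta_L\beta\ra\]
is a nondegenerate $*$-invariant Hermitian form. Every such form is a real multiple of this one. For $e=\pm1$, it is definite of sign $(-1)^pe$ on the $e$-eigenspace of $\theta_L$ in $L^p$. These eigenspaces are mutually orthogonal. This proves (b).

If $w_0=-1$ on $\ft$, then $\theta$ is conjugation by $w_0$. So $L$ is Hermitian and $\theta_L=\pm w_0$. Thus (c) follows from (b).

\sub{4.3. Proof of Theorem 0.6 for real $s$.}
Let $\xi'=(s',1/2)$ run through the real points of $\Lie T$ near $\xi$. As noted in 2.5, the fibre of $\bL_Q$ at $\xi'$ is the simple module attached to $(s',Q)$, and $V_Q$ does not depend on $\xi'$. The pairing of 2.4 is defined over the local ring of $S_T$ at $\xi$. It therefore gives a continuous family of nondegenerate $\bullet$-invariant forms on these fibres.

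If $L$ is Hermitian, the involution $\Theta$ of 2.5(a) acts on the whole family. On the associated graded space of each fibre it acts as it does on $V_Q=\bL_Q/S_T^{>0}\bL_Q$. The rational points $\xi'$ are dense, and $\Theta$ is self-adjoint at these points by 4.2. Hence it is self-adjoint at every $\xi'$.

The signature of a continuous family of nondegenerate forms is locally constant. So the signature formulas at $\xi$ follow from those at a nearby rational point. The criteria for unitarity are consequences of these formulas. Theorem 0.6 is proved.

\sub{4.4.}
We mention one consequence. The space $\gr L$ is a graded module over $\CC[W]\ltimes S(\ft^*)$.
\claim{a}{If $L$ is Hermitian and the graded module $\gr L$ is indecomposable, then $L$ is unitary.}
Indeed, $\theta(\omega)+\omega$ lies in $\CC[W]$ for every $\omega\in\ft^*$. So the involution of $\gr L$ which is $(-1)^p\theta_L$ in degree $p$ is a module endomorphism. It must be $\pm1$, and Theorem 0.6(b) applies.

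\section*{5. Jantzen filtrations}

We prove Theorem 0.8 by applying Theorem 0.4 to a deformation of the standard module and passing to the limit.

\sub{5.1.}
We keep the notation of 2.3 and 2.4. Put $\nu=s-h/2$; this element centralizes $(x,h,f)$. The constructions of 2.4 can be carried out with $T$ replaced by $T\times T_h$. We restrict the resulting modules to the line
\[t\mapsto\bigl((1+t)\xi,\,-t\kappa/2\bigr)\]
in $\Lie(T\times T_h)$. The image of this line in $\Lie(G\times\CC^*)$ is $t\mapsto(s+t\nu,1/2)$.

From $\Lambda$ we obtain in this way an $\HH$-module $\Delta[t]$ which is free over $\CC[t]$. It has a $\bullet$-invariant form whose values are rational functions regular at $t=0$. Its fibre at $t=0$ is $\Delta$. Let $\Delta^n\subset\Delta$ be the image of
\[\{\alpha\in\Delta[t];\ \la\alpha,\beta\ra\text{ is divisible by }t^n\text{ for all }\beta\in\Delta[t]\}.\]
The $n$-th \emph{Jantzen layer} is $J_n=\Delta^n/\Delta^{n+1}$, equipped with the form $(t^{-n}\la\,,\ra)|_{t=0}$.

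For $Q=\IC(\cO,\cE)$, the module $\Delta_Q=\Hom_A(\cE_x,\Delta)$ is Lusztig's standard module \cite{L3}, \cite{So}. Its continuous parameter is $\nu$. We put $J_n(\Delta_Q)=\Hom_A(\cE_x,J_n)$.

\sub{5.2.}
Write $S_{T_h}=\CC[u]$, so that $u$ is a nonzero real multiple of $t$ on our line. For each $Q'$ we have:
\claim{a}{The $\CC[u]$-module $H_{T_h}(i_x^*Q'_X)$ is freely generated by $A$-stable subspaces $G_n(Q')$ of degree $-n$, for $n\ge0$. The module $H_{T_h}(i_x^!Q'_X)$ embeds in it as the submodule generated by the spaces $u^nG_n(Q')$.}
This is the argument of \cite[\S14]{BL}, which we recall. If $Q'_X$ is supported at $x$, there is nothing to prove. Otherwise both modules are free, by purity, and the second embeds in the first. Up to a shift, the quotient is the intersection cohomology of the projective variety $(X^0-\{x\})/T_h$ with the corresponding coefficients. The element $u$ acts on it as a nonzero multiple of an ample class. We take $G_n(Q')$ to be the primitive part in degree $-n$. Then (a) is the hard Lefschetz theorem.

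By 2.3(a), up to an even shift depending only on $x$, we have
\[R=\bigoplus_{Q',\,k}Q'_X[\dim\cO-k]\otimes V_{Q'}^k .\]
So $\Delta[t]$ has a basis consisting of elements $b=u^ne\otimes v$, with $e\in G_n(Q')$ and $v\in V^k_{Q'}$. We put $n(b)=n$ and $\deg b=n+k$. Up to a constant, $\deg b$ is the cohomological degree of $b$.

By 2.4, near $t=0$ the elements $t^{-n(b)}b$ form a basis of the Hermitian dual of $\Delta[t]$. Hence $\la b,b'\ra$ is divisible by $t^{\max(n(b),n(b'))}$, and the matrix $(t^{-n(b)}\la b,b'\ra)$ is invertible at $t=0$. It follows that $\Delta^n$ is spanned by the $b$ with $n(b)\ge n$. We also obtain:
\claim{b}{As $t>0$ tends to $0$, the Gram matrix of the vectors $t^{-n(b)/2}b$ tends to the Gram matrix of the vectors $b$ in the orthogonal sum $\bigoplus_nJ_n$. The latter matrix is nondegenerate.}

In $\Delta=\bigoplus_{Q'}H^*(i_x^!Q'_X)\otimes V_{Q'}$, the integer $n(b)$ is the degree in the first factor. The ideal in 2.1(a) formed by the terms $\Hom^{>0}$ raises this degree. Therefore, as modules over $A$ and $\HH$,
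\[J_n=\bigoplus_{Q'}G_n(Q')\otimes L_{Q'} .\tag{c}\]
Since $G_n(Q')\cong\mathcal H_x^{-n-\dim\cO}(Q')$, this proves the assertions of Theorem 0.8 about semisimplicity and multiplicities.

By Schur's lemma the sum (c) is orthogonal. On each summand, the form is the tensor product of the chosen form on $L_{Q'}$ with a nondegenerate form on $G_n(Q')$.

\sub{5.3. End of the proof of Theorem 0.8.}
It remains to determine the signs. The basis in 5.2 does not change when $\xi$ moves as in 4.3, and the forms on the layers vary continuously and remain nondegenerate. So we may assume that $s$ is rational. Changing the sign of the form on $L_Q$ only changes $\varepsilon(Q)$. So we may also assume that the form on each $L_Q$ is normalized as in Theorem 0.4.

Fix $Q=\IC(\cO,\cE)$, and apply $\Hom_A(\cE_x,-)$ to all the spaces in 5.2. Let $t>0$ be small and rational, and apply 2.3 to $s+t\nu$ with the same triple. The group $A$ is unchanged. On $\fz\cap\fg_1$ we have $\ad(\nu)=1-\ad(h)/2$, which has only positive eigenvalues. Hence $Y$ is unchanged, while $X^0$ is replaced by $\{x\}$.

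By 2.4, the fibre of $\Hom_A(\cE_x,\Delta[t])$ at $t$ is therefore a simple module. Up to a shift, its spiral filtration is given by
\[F_p=\text{span of the }b\text{ with }\deg b\le k(Q)+2p .\]
By Theorem 0.4, the form on this fibre is nondegenerate on each $F_p$. It is definite of sign $c(-1)^p$ on $F_p\cap F_{p-1}^\perp$, for some $c=\pm1$. We let $t$ tend to $0$ along a sequence on which $c$ is constant.

Define $F_p$ on $\bigoplus_nJ_n(\Delta_Q)$ by the same formula. By 5.2(c), it is an orthogonal sum of terms $\Hom_A(\cE_x,G_n(Q'))\otimes F_{p'}L_{Q'}$, where $2p'=2p+k(Q)-k(Q')-n$. By Theorem 0.4 for the modules $L_{Q'}$, the limit form in 5.2(b) is nondegenerate on each $F_p$. Its signature on $F_p$ is thus the same as for small $t$. Hence the limit form is also definite of sign $c(-1)^p$ on $F_p\cap F_{p-1}^\perp$.

Now take the term with $p'=0$. It shows that the form on $\Hom_A(\cE_x,G_n(Q'))$ is definite of sign
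\[c\,(-1)^{(n+k(Q')-k(Q))/2}.\]
The case $n=0$, $Q'=Q$ gives $c=1$. By 2.4(c) we may define
\[\varepsilon(Q)=(-1)^{(k(Q)+\dim\cO)/2}.\]
For $n=\dim\cO'-\dim\cO-2i$, the sign above equals $(-1)^i\varepsilon(Q)\varepsilon(Q')$. Theorem 0.8 is proved.

\section*{6. Examples}

In this section $G$ is semisimple and simply connected, and $M$ is a maximal torus whose Lie algebra $\ft$ contains $s$. We write $\cB$ for the flag variety and $\cB_y$ for the Springer fibre of $y\in\cN$.

\sub{6.1. Computation of $\Pi_{\sigma,Q}$.}
By 4.3 we may take $s$ rational. Let $\mu\in\ft$ be rational, with $\alpha(\mu)\notin\ZZ$ for all roots $\alpha$. Let $B_\mu$ be the Borel subgroup defined by the roots with $\alpha(\mu)>0$. Let $\fa_\mu$ be the sum of the root spaces with $\alpha(\mu)>1$. Denote by $I_\mu$ and $I'_\mu$ the direct images of the constant sheaves under the maps
\[G\times^{B_\mu}\fa_\mu\to\cN,\qquad G_0\times^{B_\mu\cap G_0}(\fa_\mu\cap\fg_1)\to\fg_1 .\]
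Thus $I_\mu$ is a spiral induction. Let $W_s$ be the stabilizer of $s$ in $W$. The restriction formula of \cite[5.4(b), 5.6]{LY1} becomes
\[\Res(I_\mu)\cong\bigoplus_{w\in W_s\backslash W}I'_{w\mu}[-2\ell(w\mu)],\tag{a}\]
where
\[\ell(\mu)=\sharp\{\alpha;\ \alpha(s)>0>\alpha(\mu)\}+\sharp\{\alpha;\ \alpha(s)>1,\ \alpha(\mu)>1\}.\]

In the Grothendieck group of semisimple complexes, let $v$ denote the shift. By \cite[8.4(b)]{LY1}, each $K_\sigma$ is a $\QQ(v)$-linear combination of the $I_\mu$. Combinatorial algorithms relating induced complexes to simple perverse sheaves are given in \cite{LY2} for the $I_\mu$, and in \cite{L6} for the $I'_\mu$. Together with (a), they determine the polynomials $\Pi_{\sigma,Q}$ from the root system. No matrices for $L_Q$ or for intertwining operators are required.

\sub{6.2. The group $SL_2$.}
Here $K$ is the sum of $\CC_\cN[2]$ and the skyscraper sheaf at $0$. The element $w_0$ acts on these two summands by opposite signs. Let $\alpha$ be a root with $\alpha(s)\ge0$.

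If $\alpha(s)<1$, then $\fp_1=0$, and the two polynomials are $1$ and $q$. So the module is unitary. If $\alpha(s)>1$, then $\fp_1=\fu_1$ is a line, and both polynomials are $1$. So the module is not unitary. If $\alpha(s)=1$, there are two modules of dimension $1$. Thus Theorem 0.6(c) gives the complementary series and its endpoint.

\sub{6.3. Tempered modules.}
Let $s=h/2$, with notation as in 2.3. Then $X^+=\{x\}$ and $R$ is the stalk of $K_X$ at $x$. For $Q=\IC(\cO,\cE)$ we obtain $V_Q=\Hom_A(\cE_x,H^*(\cB_x))$, up to a shift. So the $\Pi_{\sigma,Q}$ are Green polynomials in this case.

\sub{6.4. Some remote complementary series.}
Assume that $G$ is almost simple, that $w_0=-1$, and that $\fg_1=0$. There is then a single module $L_Q$, and $V_Q=H^*_c(\fu_1,K)$. We show:
\claim{a}{If $\dim\fu_1$ is even and $\fu_1-\{0\}$ is contained in the minimal nilpotent orbit, then $L_Q$ is unitary.}
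Let $e$ be a minimal nilpotent element. The modules of 6.3 for $x=0$ and $x=e$ are unitarily induced, and their spaces $V$ are $H^*(\cB)$ and $H^*(\cB_e)$. By Theorem 0.6(c), $w_0$ acts on $H^{2i}(\cB)$ and on $H^{2i}(\cB_e)$ as $c(-1)^i$. The sign $c$ is the same in both cases, since $H^0(\cB)=H^0(\cB_e)$.

The case $\fu_1=0$ is now clear, so let $\dim\fu_1=2l>0$. The cohomology sheaves of $K$ are constant on $\fu_1-\{0\}$. The cohomology with compact support of this variety lies in degrees $1$ and $4l$. Hence every irreducible constituent of $H_c^{2i}(\fu_1,K[-d])$ occurs in $H^{2i}(\cB)$ or in $H^{2i-4l}(\cB_e)$. In both cases $w_0$ acts on it as $c(-1)^i$. Now (a) follows from Theorem 0.6(c).

For type $G_2$ and $l=1$, this is the second region of spherical complementary series in \cite{Mu}. In types $E_7$ and $E_8$ it accounts for several of the regions found by case-by-case methods in \cite{BC3}.

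\end{document}
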